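\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,bm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fS}{\mathfrak S}
\newcommand{\bh}{\bm h}
\newcommand{\bk}{\bm k}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}
\title[Gaussian moments of primes in progressions]{Gaussian moments of every order for primes in arithmetic progressions}
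\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hooley, and de la Bret\`eche and Fiorilli, conjectured that the moments of $\psi(x;q,a)$ over the reduced classes $a$ are asymptotically Gaussian. For every $n$ we prove the conjectured formula for the $n$-th moment, with $x$ as large as $q^{1+\vartheta}$ for some $\vartheta=\vartheta(n)>0$, for all $q$ outside a set of power-saving density. The result covers sharp and smooth weights, and for the sharp weight it gives the predicted secondary term with a power-saving error. The only information needed on zeros is the recently established zero-free half-plane for Dirichlet $L$-functions. The proof moves small prime factors between the variables of a bilinear sum, and uses no inverse theorem for the Gowers norms.
\end{abstract}
\maketitle

\section{Introduction}

Most of what is known about the distribution of $\psi(x;q,a)$, as $a$ runs over the reduced classes to a large modulus, concerns the variance. On average over $q$, it was bounded by Barban~\cite{B66} and by Davenport and Halberstam~\cite{DH66}, and evaluated by Montgomery~\cite{M70} and Hooley~\cite{H75}. Under GRH, Friedlander and Goldston~\cite{FG96} evaluated it for almost all individual $q\geq x^{3/4+\eps}$.

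Hooley~\cite{H77} predicted that the higher moments are Gaussian on average over $q\leq Q$, for $x/(\log x)^A\leq Q=o(x/\log x)$. In that range the third moment has been studied by Hooley~\cite{H98}, Vaughan~\cite{V03} and Parry~\cite{P24}. De la Bret\`eche and Fiorilli~\cite{BF} used positivity in the explicit formula to prove $\Omega$-results of Gaussian size for all even moments. Guided by a computation under GRH and linear independence of zeros, they conjectured an asymptotic formula for every moment and every individual modulus with $(\log_2x)^{1+\eps}\leq q\leq x^{1-\eps}$. Here $\log_2=\log\log$. Adapting the work of Montgomery and Soundararajan~\cite{MS04} on short intervals, Leung~\cite{L24} showed that for the largest of these moduli such a formula would follow from a prime tuple conjecture with a power-saving error term.

The difficulty is the following. The $n$-th moment is made of about $(x/q)^n$ counts of prime tuples $a+h_1q,\dots,a+h_nq$, and their sum cancels down to size $(x/q)^{n/2}$. Each count is thus needed to within a power of $x/q$. For $n\geq4$ these counts are beyond the circle method, even after averaging over $q$. They are accessible to the theory of Green, Tao and Ziegler~\cite{GT10,GTZ12}, whose quantitative forms~\cite{TT,Len,LSS,MTW} save at best a factor $\exp(-(\log x)^c)$. Such bounds suffice when the number of terms is small, as in the work of Kravitz, Woo and Xu~\cite{KWX} on random polynomials, but they say nothing about our moments once $q\leq x^{1-\eps}$. We know of no earlier asymptotic for a moment of order $n\geq4$ in that range, even on average over $q$ and under GRH.

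In this paper we obtain such an asymptotic for every $n$. We use the following theorem of OpenAI~\cite[Theorem 1.1]{O26}:
\begin{equation}\label{QRH}
L(s,\chi)\neq0\quad\text{for all Dirichlet characters $\chi$ and all $s$ with }\Re s>\tfrac78 .
\end{equation}
It enters only in Lemma~\ref{linear}, and it is of course implied by GRH.

To state the results, fix $\delta>0$. Let $\mathcal W_\delta$ be the set of $\eta:\R\to\R$ such that $w(u):=u^{-1/2}\eta(\log u)$ tends to $0$ at infinity and has total variation $O((1+U)^{-1-\delta})$ on $(U,\infty)$ for all $U\geq0$. This set contains the class $\mathcal S_\delta$ of smooth weights of~\cite{BF}. It also contains the classical weight $\eta_0(t):=e^{t/2}1_{t\leq0}$. As in~\cite{BF}, put
\[
\psi_\eta(x;q,a):=\sum_{m\equiv a\,(\mathrm{mod}\,q)}\frac{\Lambda(m)}{m^{1/2}}\eta\Big(\log\frac mx\Big),
\]
so that $\psi_{\eta_0}(x;q,a)=\psi(x;q,a)/\sqrt x$. Let $\psi_\eta(x,\chi_{0,q})$ be the same sum over all $m$ coprime to $q$, and define
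\[
M_n(x,q;\eta):=\frac1{\phi(q)}\sum_{\substack{a\,(\mathrm{mod}\,q)\\(a,q)=1}}\Big(\psi_\eta(x;q,a)-\frac{\psi_\eta(x,\chi_{0,q})}{\phi(q)}\Big)^n.
\]
We write $\mu_n$ for the $n$-th moment of the standard Gaussian and $\gamma_0$ for Euler's constant, and we set
\[
\lambda:=\frac{x}{\phi(q)\log q},\qquad \beta_q:=-\gamma_0-\log2\pi-\sum_{p\mid q}\frac{\log p}{p-1}.
\]

\begin{theorem}\label{main}
Let $n\geq1$ and $\delta>0$. There are constants $\kappa_n>0$ and $\vartheta=\vartheta(n,\delta)>0$, and a set $\cE_n$ with $|\cE_n\cap[1,Q]|\ll_nQ^{1-\kappa_n}$, such that the following holds. For $\eta\in\mathcal W_\delta$, $q\notin\cE_n$ and $\phi(q)\log q\leq x\leq q^{1+\vartheta}$,
\begin{equation}\label{main1}
M_n(x,q;\eta)=\Big(\frac{\log q}{\phi(q)}\Big)^{n/2}\Big(\mu_n\|\eta\|_2^n+O_{n,\eta}\Big(\lambda^{-\frac1{8n}}+\frac{(\log_2q)^6}{\log q}\Big)\Big).
\end{equation}
If in addition $x\geq q^{1+\eps}$, then
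\begin{equation}\label{main2}
M_n(x,q;\eta_0)=\mu_n\Big(\frac{\log q+\beta_q}{\phi(q)}\Big)^{n/2}+O_{n,\eps}\Big(\frac{(q/x)^{\frac1{9n}}}{\phi(q)^{n/2}}\Big).
\end{equation}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item Formula~\eqref{main1} proves the moment conjecture of~\cite{BF} for $q\notin\cE_n$ in the range $x^{1/(1+\vartheta)}\leq q\leq x^{1-\eps}$. The constant $\beta_q$ in~\eqref{main2} is the one that~\cite{BF} attaches to $\eta_0$ on the side of the zeros.
\item The set $\cE_n$ depends on neither $x$ nor $\eta$. It is small enough for the theorem to apply to almost all prime moduli.
\item We do not prove the conjecture in full. Some moduli are excluded, and our $\vartheta$ is small and decreases rapidly with $n$. An exponent independent of $n$ would give, for almost all $q$, a prime below $q^{1+\eps}$ in every reduced class, which seems far out of reach.
\end{enumerate}
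\end{remark}

Averaging over $q$, we can bound the moments of these moments. The case $s=1$ contains the dyadic form of Hooley's prediction and extends it from a logarithmic range to a power range.

\begin{cor}\label{hooley}
Let $n,s\geq1$ and $\eta\in\mathcal W_\delta$. There is $\vartheta=\vartheta(n,s,\delta)>0$ such that for $x^{1-\vartheta}\leq Q=o(x/\log x)$,
\[
\sum_{Q/2<q\leq Q}\Big|\Big(\frac{\phi(q)}{\log q}\Big)^{n/2}M_n(x,q;\eta)-\mu_n\|\eta\|_2^n\Big|^s=o(Q).
\]
\end{cor}

The second conjecture of~\cite{BF} asserts that
\[
E(x;q,a):=\Big(\frac{\phi(q)}{x\log q}\Big)^{1/2}\Big(\psi(x;q,a)-\frac{\psi(x,\chi_{0,q})}{\phi(q)}\Big)
\]
has a Gaussian limit law. We obtain this law to any prescribed accuracy in a power range.

\begin{cor}\label{gauss}
For every $\eps>0$ there is $\vartheta>0$ such that, for all but $O_\eps(Q^{1-\vartheta})$ moduli $q\leq Q$, for all $x$ with $\vartheta^{-1}\phi(q)\log q\leq x\leq q^{1+\vartheta}$ and all $V\in\R$,
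\[
\Big|\frac{|\{a\,(\mathrm{mod}\,q):(a,q)=1,\ E(x;q,a)>V\}|}{\phi(q)}-\int_V^\infty e^{-u^2/2}\frac{du}{\sqrt{2\pi}}\Big|\leq\eps.
\]
\end{cor}

In particular, for any fixed $V$ and almost all $q$ in a suitable power range, each of the inequalities $E>V$ and $E<-V$ holds for a positive proportion of the classes. The $\Omega$-result of~\cite{BF}, which allows much smaller moduli, provides one class and one value of $x$ with $|E|\gg1$.

The arithmetic input is the next theorem, which establishes a version of Leung's hypothesis for almost all moduli. For a finite set $\mathcal A\subset\Z$, let
\[
\fS(\mathcal A):=\prod_p\Big(1-\frac1p\Big)^{-|\mathcal A|}\Big(1-\frac{|\mathcal A\ \mathrm{mod}\ p|}p\Big).
\]

\begin{theorem}\label{tuples}
For every $k\geq1$ there are $\kappa_k\in(0,\frac1{100})$ and a set $\cE_k$ with $|\cE_k\cap[1,Q]|\ll_kQ^{1-\kappa_k}$ such that
\[
\sum_{m\leq y}\prod_{h\in\cH}\Lambda(m+hq)=\fS(q\cH)\,y+O_k(q^{1-\kappa_k})
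\]
for all $q\notin\cE_k$, all $0\leq y\leq q^{1+\kappa_k}$ and all sets of integers $\cH\subset[1,q^{\kappa_k}]$ with $1\leq|\cH|\leq k$.
\end{theorem}

To prove it we need a power saving for the Gowers norms of $\Lambda$ minus a short divisor sum. We pass from the $U^s$ norm to the $U^{s-1}$ norm directly, in the spirit of the degree lowering of Peluse~\cite{Pe19} and Peluse--Prendiville~\cite{PP}. Dual functions lie in a class that is closed under products and dilations (compare Host and Kra~\cite{HK}). In Section~\ref{sec2} we show that a function in this class has nearly the same mean on the multiples of a typical small prime as on all integers. Comparisons of this kind are familiar from Elliott's inequality and from Tao's work~\cite{T16}, but here they save a power. In Section~\ref{sec3} we use them to move prime factors, one at a time, from the modulus of a Type~I sum to its smooth variable. This handles Type~I sums of level $x^{1-\eps}$, so that only Type~II sums with one very short variable remain, and those yield to differencing. Theorem~\ref{tuples} follows in Section~\ref{sec4}. The last two sections compute the moments. There we follow the plan of~\cite{MS04,L24}, organized around a random model of the kind introduced by Granville~\cite{G95}.

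\section{Dual functions and small primes}\label{sec2}

We write $e(t):=e^{2\pi it}$ and $[M]:=\Z\cap[1,M]$. The distance from $t$ to $\Z$ is $\|t\|$, an average is denoted by $\E$, and $c_d(m)$ is the Ramanujan sum. In Sections~\ref{sec2}--\ref{sec4}, $N$ is a large prime, $G:=\Z/N\Z$, and functions on $G$ are viewed as periodic functions on $\Z$. We put $\widehat g(\xi):=\E_{t\in G}\,g(t)e(-\xi t/N)$. For real $g$ and $\bh=(h_1,\dots,h_s)$, let
\[
\Delta_{\bh}g(t):=\prod_{\omega\in\{0,1\}^s}g(t+\omega\cdot\bh),\qquad \|g\|_{U^s}^{2^s}:=\E_{t\in G,\,\bh\in G^s}\,\Delta_{\bh}g(t).
\]
These norms increase with $s$, and $\|g\|_{U^2}^4=\sum_\xi|\widehat g(\xi)|^4$. The letters $c,C$ denote positive constants that depend only on $s$ and may change from line to line. Implied constants may also depend on $s$.

A \emph{cylinder product} in $m_1,\dots,m_s$ is a product $F_1\cdots F_s$, where $|F_i|\leq1$ and $F_i$ does not depend on $m_i$. If each $m_i$ runs over a finite set, $F$ is a cylinder product and $\Phi$ is arbitrary, then $s$ applications of Cauchy--Schwarz give (see~\cite[Appendix B]{GT10})
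\begin{equation}\label{box}
\big|\E_{\bm m}\Phi(\bm m)F(\bm m)\big|^{2^s}\leq\E_{\bm m^0,\bm m^1}\prod_{\omega\in\{0,1\}^s}\mathcal C^{|\omega|}\Phi(m_1^{\omega_1},\dots,m_s^{\omega_s}),
\end{equation}
where $\mathcal C$ is complex conjugation.

\begin{definition}
For $s\geq2$, let $\K_s$ be the set of $D:\Z\to\mathbb C$ such that $D(m_1+\dots+m_s)$ is a finite convex combination of cylinder products on $\Z^s$.
\end{definition}

It is immediate that $\K_s$ is closed under products, conjugation and the substitutions $m\mapsto am+b$ with $a,b\in\Z$. It contains $m\mapsto e(\theta m)$ for all $\theta\in\R$.

\begin{lemma}\label{dual}
For $g:G\to[-1,1]$, the dual function
\[
\D_sg(m):=\E_{\bh\in G^s}\prod_{\omega\neq0}g(m+\omega\cdot\bh)
\]
belongs to $\K_s$. If $s\geq3$, then
\begin{equation}\label{peel}
\D_sg(m)=\E_{t\in G}\,g(m+t)K_t(m)\qquad\text{with }K_t\in\K_{s-1},
\end{equation}
and for $1\leq b<N$ and $y\leq N$ we have
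\begin{equation}\label{smallb}
\sum_{a\leq y/b}\D_sg(ab)\ll N(\log N)\|g\|_{U^{s-1}}.
\end{equation}
\end{lemma}

\begin{proof}
In $\D_sg(m_1+\dots+m_s)$, replace each $h_i$ by $h_i-m_i$. The factor indexed by $\omega\neq0$ is then independent of any $m_i$ with $\omega_i=1$, which proves the first claim. Identity~\eqref{peel} holds with $t=h_s$ and $K_t=\D_{s-1}(\Delta_tg)$. Since $K_t(m)e(-\xi m/N)$ is periodic and lies in $\K_{s-1}$, inequality~\eqref{box} on $[N]^{s-1}$ gives $|\widehat{\D_sg}(\xi)|\leq\|g\|_{U^{s-1}}$. Now~\eqref{smallb} follows by Fourier inversion, because $\sum_\xi|\sum_{a\leq y/b}e(ab\xi/N)|\ll N\log N$.
\end{proof}

\begin{lemma}\label{corr}
If $D\in\K_s$ and $f:\Z\to\R$ is supported on $[M]$, then
\[
\Big|\frac1M\sum_mf(m)D(m)\Big|^{2^s}\ll\frac1{M^{s+1}}\sum_{\bh\in\Z^s}\sum_m\Delta_{\bh}f(m).
\]
\end{lemma}

\begin{proof}
Apply~\eqref{box} to $\Phi=f(m_1+\dots+m_s)$, with $|m_1|\leq sM$ and $m_2,\dots,m_s\in[M]$. For any $m_2,\dots,m_s$, the variable $m_1$ covers the whole support of $\Phi$. The left side of~\eqref{box} is therefore comparable to the left side above. The right side of~\eqref{box} is $\ll M^{-2}\,\E(\sum_m\Delta_{\bk}f(m))^2$, where $\bk=(m_i^1-m_i^0)_{i\geq2}$ takes each value with probability $O(M^{1-s})$. Expanding the square gives the claim.
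\end{proof}

The main lemma of this section says that a function in $\K_s$ does not correlate with divisibility by a typical small prime. Recall that $c_p(m)=p1_{p\mid m}-1$.

\begin{lemma}\label{blind}
Let $D\in\K_s$, $P\geq2$ and $M\geq P^{2^{s+2}}$. Let $I\subset[M]$ be an interval. If $\E_p$ denotes the average over the primes in $(P,2P]$, then
\[
\E_p\Big|\sum_{m\in I}c_p(m)D(m)\Big|\ll MP^{-c}.
\]
\end{lemma}

\begin{proof}
By taking real and imaginary parts, it is enough to bound $\sum fD$ for $f=1_I\,\E_p\,\epsilon_pc_p$ with arbitrary signs $\epsilon_p$. We use Lemma~\ref{corr}. The sum $\sum_{\bh,m}\Delta_{\bh}f(m)$ is an average, over tuples $(p_\omega)$ of $2^s$ primes, of
\[
\pm\sum_{(m,\bh)\in\Omega}\prod_\omega c_{p_\omega}(m+\omega\cdot\bh),
\]
where $\Omega\subset[-M,M]^{s+1}$ is convex. Both the size and the period of the summand are at most $(2P)^{2^s}$. Tiling $\Omega$ by period cubes, we bound this sum by $O(M^{s+1}|\mathfrak m|+M^sP^{2^{s+1}})$, where $\mathfrak m$ is the mean of the summand over a period.

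The mean $\mathfrak m$ factors over the distinct primes in the tuple. A prime that occurs once contributes $0$. A prime that occurs $j\geq2$ times contributes $O(P^{j-2})$, since any two of the forms $m+\omega\cdot\bh$ are independent modulo $p$ and $|c_p|$ has mean at most $2$. There are $O(P^\ell)$ tuples with $\ell$ distinct primes, and each has $\mathfrak m\ll P^{2^s-2\ell}$. Hence the average of $|\mathfrak m|$ is $\ll P^{-1}(\log P)^{2^s}$, and the lemma follows.
\end{proof}

\section{Bilinear sums}\label{sec3}

Throughout this section, $s\geq3$, $g:G\to[-1,1]$ and $D:=\D_sg$. We bound Type~I and Type~II sums of $D$ in terms of $\|g\|_{U^{s-1}}$.

\begin{proposition}\label{typeI}
For $2\leq z<N$ we have
\[
\sum_{b\leq N/z}\max_{y\leq N}\Big|\sum_{a\leq y/b}D(ab)\Big|\ll N(\log N)^3\big(z^{-c}+z^2\|g\|_{U^{s-1}}\big).
\]
\end{proposition}

\begin{proof}
Define $P$ by $P^{2^{s+2}}=z/2$. We may assume that $P\geq2$. First fix $y\leq N$, and put
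\[
T(b):=\frac bN\sum_{a\leq y/b}D(ab),\qquad\mathcal T(B):=\sum_{B<b\leq2B}\frac{|T(b)|^2}b.
\]
Note that $|T(b)|\leq1$. We claim that
\begin{equation}\label{recursion}
\mathcal T(B)=\E_p\mathcal T(B/p)+O(P^{-c})\qquad(z/2\leq B\leq N/z).
\end{equation}

For $B<b\leq2B$ we have
\[
\frac{|T(b)|^2}b=\frac1{N^2}\sum_{a,a'\leq N/B}b\,D(ab)\overline{D(a'b)}\,1_{b\leq y/\max(a,a')}.
\]
For each pair $a,a'$, the function $b\mapsto D(ab)\overline{D(a'b)}$ lies in $\K_s$. Lemma~\ref{blind} with $M=2B$ and partial summation thus give $\E_p\sum_{B<b\leq2B}c_p(b)|T(b)|^2/b\ll P^{-c}$. In other words,
\[
\mathcal T(B)=\E_p\sum_{B/p<d\leq2B/p}\frac{|T(pd)|^2}d+O(P^{-c}).
\]
Every $d$ here lies in $(B/2P,2B/P)$. For such $d$, Lemma~\ref{blind} with $M=N/d$ gives
\[
\E_p|T(pd)-T(d)|=\frac dN\,\E_p\Big|\sum_{m\leq y/d}c_p(m)D(dm)\Big|\ll P^{-c}.
\]
Since $\sum1/d\ll1$ over this range, \eqref{recursion} follows.

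After $O(\log N)$ applications of~\eqref{recursion}, only values $B<z/2$ remain. For those, \eqref{smallb} gives $\mathcal T(B)\ll(z\|g\|_{U^{s-1}}\log N)^2$. By Cauchy--Schwarz on each dyadic interval,
\[
\sum_{b\leq N/z}\Big|\sum_{a\leq y/b}D(ab)\Big|\ll N(\log N)^2\big(z^{-c'}+z\|g\|_{U^{s-1}}\big)
\]
for some $c'=c'(s)\in(0,1)$. To insert the maximum, let $K=\lceil z^{c'/2}\rceil$. Rounding $y$ to a multiple of $N/K$ changes the inner sum by $O(N/(Kb)+1)$, and we add the above bound over the $K$ multiples.
\end{proof}

For Type~II sums, put $r:=s-1\geq2$ and $\Gamma(\bh):=\E_{t\in G}\Delta_{\bh}g(t)$ for $\bh\in\Z^r$. Let $B$ be an integer with $2\leq B\leq N^{c_0}$, where $c_0=c_0(s)>0$ is small. Let $A:=\lfloor N/B\rfloor$, and let $\E_b$ be the average over $B<b\leq2B$.

\begin{lemma}\label{diagonal}
We have $\ \E_{|h_1|,\dots,|h_r|<A}\,|\E_b\Gamma(b\bh)|^2\ll B^{-c}+B^C\|g\|_{U^r}^{2^r}$.
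\end{lemma}

\begin{proof}
We may assume that $B$ is large. Write $\bh=(h,\bk)$, fix $\bk\in\Z^{r-1}$ for now, and put $g_b:=\Delta_{b\bk}g$ for all $b\geq1$. Then
\[
\Gamma(b\bh)=\E_tg_b(t)g_b(t+bh)=\sum_\xi|\widehat{g_b}(\xi)|^2e(bh\xi/N),\qquad\sum_\xi|\widehat{g_b}(\xi)|^2\leq1.
\]
Let $F_A(\theta):=|\E_{a\in[2A]}e(a\theta)|^2$. Majorize the average over $|h|<A$ by a constant times the average over $h=a-a'$ with $a,a'\in[2A]$, and expand the square. This gives
\begin{equation}\label{supW}
\E_{|h|<A}|\E_b\Gamma(b\bh)|^2\ll\sup_\theta\E_bS_b(\theta),\qquad S_b(\theta):=\sum_\xi|\widehat{g_b}(\xi)|^2F_A\Big(\frac{b\xi}N-\theta\Big).
\end{equation}
Put $\ell:=2^{r-1}$ and $V:=B^{2^\ell+1}$. Call $\theta$ \emph{major} if $\|v\theta\|\leq V/A$ for some $v\in[V]$, and \emph{minor} otherwise.

Suppose that $\theta$ is minor. We have $S_b(\theta)=\E_tg_b(t)\Psi_b(t)$, where
\[
\Psi_b(t):=\E_{a,a'\in[2A]}\,g_b(t+(a-a')b)\,e(-(a-a')\theta).
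\]
This function is bounded by $1$, and shifting $a$ shows that
\begin{equation}\label{eigen}
\Psi_b(t+jb)=e(j\theta)\Psi_b(t)+O(|j|/A).
\end{equation}
Since $S_b(\theta)\geq0$, we may majorize $\E_b$ by a constant times the average over $b=m_1+\dots+m_\ell$ with $m_i\in[2B]$. Write $g_b(t)=\prod_{j\leq\ell}g(t+bd_j)$, where $d_1,\dots,d_\ell$ are the numbers $\omega\cdot\bk$. After replacing $t$ by $t-\sum_id_im_i$, the $j$-th factor no longer depends on $m_j$. By~\eqref{box} and H\"older's inequality,
\[
(\E_bS_b(\theta))^{2^\ell}\ll\E_{\bm m^0,\bm m^1}\E_t\Pi(t),\qquad\Pi(t):=\prod_{\omega\in\{0,1\}^\ell}\mathcal C^{|\omega|}\Psi_{b_\omega}(t-t_\omega),
\]
with $b_\omega=\sum_im_i^{\omega_i}$ and $t_\omega=\sum_id_im_i^{\omega_i}$. Let $L:=\prod_\omega b_\omega\ll V/B$. By~\eqref{eigen}, we have $\Pi(t+L)=e(v\theta)\Pi(t)+O(L/A)$, where $v$ is the integer
\[
v=L\sum_\omega\frac{(-1)^{|\omega|}}{b_\omega}=L\int_0^\infty\prod_{i\leq\ell}\big(e^{-um_i^0}-e^{-um_i^1}\big)\,du .
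\]
For all but a proportion $O(1/B)$ of the pairs $\bm m^0,\bm m^1$, we have $m_i^0\neq m_i^1$ for every $i$. The integrand then has constant sign, so $1\leq|v|\leq V$ and $\|v\theta\|>V/A$. Averaging over $t\in G$ gives $\E_t\Pi(t)\ll L/V\ll1/B$. Hence $\E_bS_b(\theta)\ll B^{-1/2^\ell}$.

Suppose now that $\theta$ is major. The terms of $S_b(\theta)$ with $\|b\xi/N-\theta\|\geq B/A$ contribute $O(B^{-2})$. Every other $\xi$ belongs to
\[
\Xi:=\{\xi\in G:\ \|u\xi/N\|\leq2BV/A\text{ for some }u\in[2BV]\}.
\]
As $2BV<N$, this set has $O(B^C)$ elements, and it depends on neither $\theta$ nor $\bk$. The supremum in~\eqref{supW} is therefore
\[
\ll B^{-c}+\sum_{\xi\in\Xi}\E_b\,|\widehat{\Delta_{b\bk}g}(\xi)|^2.
\]
Finally we average over $\bk$. For each $b$ the vectors $b\bk$ are distinct modulo $N$, so we may extend the average to $G^{r-1}$ at the cost of a factor $O(B^{r-1})$. For any real $f$,
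\[
\E_{k\in G}|\widehat{\Delta_kf}(\xi)|^2=\sum_\zeta|\widehat f(\zeta)|^2|\widehat f(\xi-\zeta)|^2\leq\|f\|_{U^2}^4.
\]
Thus $\E_{\bk\in G^{r-1}}|\widehat{\Delta_{\bk}g}(\xi)|^2\leq\|g\|_{U^r}^{2^r}$, which completes the proof.
\end{proof}

\begin{proposition}\label{typeII}
For $y\leq N$ and $\alpha:\Z\to[-1,1]$ we have
\[
\sum_{B<b\leq2B}\Big|\sum_{a\leq y/b}\alpha(a)D(ab)\Big|\ll N(\log N)\big(B^{-c}+B^C\|g\|_{U^{s-1}}^{1/2}\big).
\]
\end{proposition}

\begin{proof}
We may assume that $\alpha$ is supported on $[A]$. Write the indicator of $[y/b]$ as an integral of the functions $e(\theta a)$, with total mass $O(\log N)$, and insert~\eqref{peel}. The function $a\mapsto e(\theta a)K_t(ab)$ lies in $\K_r$. Apply Lemma~\ref{corr} to $f(a)=\alpha(a)g(ab+t)$, and then H\"older's inequality in $b$ and $t$. This bounds the sum by $O(N\mathcal U^{1/2^r}\log N)$, where
\[
\mathcal U=\frac1{A^{r+1}}\sum_{\bh,a}\Delta_{\bh}\alpha(a)\,\E_b\E_t\Delta_{b\bh}g(ab+t)\ll\E_{|h_1|,\dots,|h_r|<A}|\E_b\Gamma(b\bh)|.
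\]
The result follows from Cauchy--Schwarz and Lemma~\ref{diagonal}.
\end{proof}

\section{Prime tuples along almost all moduli}\label{sec4}

Fix $0<\rho\leq\frac1{100}$. Let $X$ be large, $R:=X^\rho$, and let $N\in(X,2X]$ be prime. We compare $\Lambda$ with the approximant of Heath-Brown~\cite{HB85},
\begin{equation}\label{LambdaR}
\Lambda_R(m):=\sum_{d\leq R}\frac{\mu(d)}{\phi(d)}c_d(m)=\sum_{b\mid m,\ b\leq R}\lambda_b,\qquad\lambda_b\ll(\log X)^2.
\end{equation}
Let $f:=(\Lambda-\Lambda_R)1_{[X]}$, regarded as a function on $G$. Then $\|f\|_\infty\ll X^\eps$.

\begin{lemma}\label{linear}
Uniformly in $\theta$, we have $\sum_{m\leq X}f(m)e(m\theta)\ll X^{1+\eps}R^{-1/2}$.
\end{lemma}

\begin{proof}
Write $\theta=a/d+\beta$ with $(a,d)=1$, $d\leq X/R$ and $|\beta|\leq R/(dX)$. Suppose first that $d>R$. By Vinogradov's estimate~\cite[Theorem 13.6]{IK}, the function $\Lambda$ contributes $\ll X^\eps(Xd^{-1/2}+X^{4/5}+(Xd)^{1/2})$. The function $\Lambda_R$ contributes
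\[
\ll X^\eps\sum_{b\leq R}\min(X/b,\|b\theta\|^{-1})\ll X^{2\eps}(X/d+R+d).
\]
Both bounds are acceptable.

Now let $d\leq R$. By~\eqref{QRH} and the explicit formula, $\psi(y,\chi)=1_{\chi=\chi_0}\,y+O(X^{7/8+\eps})$ for $y\leq X$ and all $\chi$ modulo $d$. Partial summation gives
\[
\sum_{m\leq X}\Lambda(m)e(m\theta)=\frac{\mu(d)}{\phi(d)}\sum_{m\leq X}e(m\beta)+O(RX^{7/8+\eps}).
\]
In the first expression for $\Lambda_R$, the frequency $-a/d$ produces the same main term. All other frequencies are at distance at least $1/(2R^2)$ from $-\theta$, and together they contribute $O(R^3)$.
\end{proof}

\begin{proposition}\label{uniform}
For every $s\geq2$ there is $\kappa=\kappa(s,\rho)>0$ such that $\|f\|_{U^s}\ll X^{-\kappa}$.
\end{proposition}

\begin{proof}
For $s=2$ this follows from Lemma~\ref{linear}, since $\|f\|_{U^2}^4\leq\|f\|_\infty^2\max|\widehat f|^2$. Let $s\geq3$ and assume that $\|f\|_{U^{s-1}}\ll X^{-\kappa'}$. Put $g:=f/\max(1,\|f\|_\infty)$ and $D:=\D_sg$, so that
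\[
\|g\|_{U^s}^{2^s}=\frac1N\sum_{m\leq X}g(m)D(m)\leq\frac1N\Big|\sum_{m\leq X}(\Lambda(m)-\Lambda_R(m))D(m)\Big|.
\]
Let $z:=X^{1/K}$, where $K$ is a large fixed integer. By~\eqref{LambdaR}, Proposition~\ref{typeI} applies to the contribution of $\Lambda_R$. For $m\leq X$, Heath-Brown's identity~\cite[Proposition 13.3]{IK} reads
\[
\Lambda(m)=\sum_{j=1}^K(-1)^{j-1}\binom Kj\sum_{\substack{d_1\cdots d_jn_1\cdots n_j=m\\d_1,\dots,d_j\leq z}}\mu(d_1)\cdots\mu(d_j)\log n_1 .
\]
For each $j$ we split the terms into two families.

If some $n_i$ exceeds $z$, let $a$ be the first such variable and let $b\leq X/z$ be the product of all the others. The coefficient of $b$ is $O(X^\eps)$, and $a$ runs over an interval with weight $1$ or $\log a$. Proposition~\ref{typeI} applies after partial summation.

Otherwise all $2j$ variables are at most $z$. The terms with $m\leq z$ contribute $O(zX^\eps)$. In the remaining terms, let $b$ be the product of the shortest initial segment of the variables whose product exceeds $z$, and let $a$ be the product of the rest. Then $z<b\leq z^2$. Once the length of the segment is fixed, the only condition linking $a$ and $b$ is $ab\leq X$, and both coefficients are real and $O(X^\eps)$. Proposition~\ref{typeII} applies after a dyadic decomposition of $b$.

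Altogether,
\[
\|g\|_{U^s}^{2^s}\ll_{K,\eps}X^\eps\big(z^{-c}+z^CX^{-\kappa'/2}\big),
\]
where $c$ and $C$ do not depend on $K$. We choose $K$ so large that $z^C\leq X^{\kappa'/4}$, and then $\eps$ small.
\end{proof}

The correlations of $\Lambda_R$ are elementary.

\begin{lemma}\label{corrR}
Let $\mathcal A\subset[X]$ have $k$ elements. For $0\leq y\leq X$,
\[
\sum_{m\leq y}\prod_{a\in\mathcal A}\Lambda_R(m+a)=\fS(\mathcal A)\,y+O_{k,\eps}\big(X^{1+\eps}R^{-1/2}+R^{2k}\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal A=\{a_1,\dots,a_k\}$, and let $\mathfrak m(\bm d)$ be the mean value of $\prod_i\mu(d_i)c_{d_i}(m+a_i)/\phi(d_i)$. This function of $m$ is bounded by $1$ and has period $[d_1,\dots,d_k]$. Our sum therefore equals $y\sum_{d_i\leq R}\mathfrak m(\bm d)+O(R^{2k})$. The complete series $\sum\mathfrak m(\bm d)$ is $\fS(\mathcal A)$; see~\cite[Lemma 3]{MS04}.

To bound the tail, let $\mathfrak a(d)$ be the sum of $|\mathfrak m(\bm d)|$ over $[d_1,\dots,d_k]=d$. It is multiplicative, supported on squarefree integers, and satisfies $\mathfrak a(p)\ll1/p$. If the $a_i$ are distinct modulo $p$, then a product of $j$ of the functions $c_p(m+a_i)$ has mean $(-1)^{j-1}(j-1)$, so that $\mathfrak a(p)\ll1/p^2$. The other primes divide $\prod_{i<j}(a_i-a_j)$. Hence
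\[
\sum_{d>R}\mathfrak a(d)\leq R^{-1/2}\prod_p\big(1+p^{1/2}\mathfrak a(p)\big)\ll X^\eps R^{-1/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{tuples}]
Take $\rho=1/(100k)$, let $\kappa=\kappa(k+1,\rho)$ be given by Proposition~\ref{uniform}, and put $\kappa_k:=\min(\rho/5,\kappa/(2k+14))$. It suffices to treat $Q<q\leq2Q$. Let $X:=2(2Q)^{1+\kappa_k}$. For $\cH\subset[(2Q)^{\kappa_k}]$ with $|\cH|=j\leq k$, and for $y\leq X/2$, put
\[
\mathcal R(q;\cH,y):=\sum_{m\leq y}\Big(\prod_{h\in\cH}\Lambda(m+hq)-\prod_{h\in\cH}\Lambda_R(m+hq)\Big).
\]
By telescoping, $\sum_{Q<q\leq2Q}|\mathcal R(q;\cH,y)|$ is a sum of $j$ expressions
\[
N^2\,\E_{m,q\in G}\,\epsilon(q)1_{[y]}(m)\prod_{h\in\cH}f_h(m+hq),
\]
where $|\epsilon|\leq1$, each $f_h$ is $O(X^\eps)$, and $f_{h_0}=f$ for some $h_0$.

The $j+2$ linear forms $q$, $m$, $m+hq$ are pairwise independent over $G$. For each of the $j+1$ forms other than $m+h_0q$, choose a vector $v_i$ in its kernel on which $m+h_0q$ takes the value $1$. Translate $(m,q)$ by $\sum_im_iv_i$ with $m_i\in G$, and apply~\eqref{box}. We obtain
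\[
\sum_{Q<q\leq2Q}|\mathcal R(q;\cH,y)|\ll X^{2+\eps}\|f\|_{U^{j+1}}\ll Q^{2+2\kappa_k-\kappa/2}.
\]
Now sum over the $O(Q^{k\kappa_k})$ sets $\cH$, and over the $O(Q^{3\kappa_k})$ values of $y$ that are multiples of $Q^{1-2\kappa_k}$. The number of $q$ for which one of these remainders exceeds $Q^{1-\kappa_k}$ in absolute value is
\[
\ll Q^{1+(k+6)\kappa_k-\kappa/2}\leq Q^{1-\kappa_k}.
\]
For the other $q$ we have $\mathcal R(q;\cH,y)\ll Q^{1-\kappa_k}$ for all $y\leq X/2$, since each summand is $O(Q^\eps)$. Lemma~\ref{corrR} with $\mathcal A=q\cH$ finishes the proof.
\end{proof}

\section{The probabilistic model}\label{sec5}

Fix $n\geq1$ and $\eta\in\mathcal W_\delta$, with associated function $w$. Implied constants may now depend on $n$, $\delta$ and $\eta$. Let $q$ be large and $\phi(q)\log q\leq x\leq q^{1+\vartheta}$. Put
\[
H:=\frac xq,\qquad\nu:=\frac q{\phi(q)},\qquad\sigma:=(\nu H\log q)^{1/2},\qquad J:=\lceil H^{1+1/\delta}\rceil,\qquad y:=J^{n+2}.
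\]
Since $\nu\ll\log_2q$, we have
\[
H\gg\frac{\log q}{\log_2q},\qquad1\leq\lambda\leq H,\qquad\log q=\sigma\lambda^{-1/2}.
\]
Let $P$ now denote the product of the primes $p\leq y$ that do not divide $q$, and let $W:=\nu P/\phi(P)$. As $y\geq\log q$, Mertens' theorem gives $W\ll\log y$ with an absolute constant. We can therefore fix $\vartheta=\vartheta(n,\delta)$ so small that
\begin{equation}\label{choice}
y\leq q^{\kappa_n/2},\qquad W\leq\tfrac12\log q.
\end{equation}

Let $m$ be uniform modulo $P$, and let $t$ be uniform on $[0,q]$ and independent of $m$. For $h\geq1$ put
\[
\varrho_h:=W1_{(m+h,P)=1},\qquad L_h:=\log(t+hq),
\]
so that $\E\varrho_h=\nu$. Given $m$ and $t$, let the $X_h$ be independent, with $X_h=L_h$ with probability $\varrho_h/L_h$ and $X_h=0$ otherwise. Set $w_h:=w(h/H)$ for $h\in[J]$ and $w_h:=0$ for other $h$. We compare
\[
Y(a):=\sum_hw_h\big(\Lambda(a+hq)-\nu\big)\qquad\text{with}\qquad Y^*:=\sum_hw_h(X_h-\nu).
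\]
We write $\E_a$ for the average over $a\in[q]$ with $(a,q)=1$.

\begin{lemma}\label{compare}
For $q\notin\cE_n$ and $1\leq k\leq n$, we have $\E_aY(a)^k=\E(Y^*)^k+O((\log q)^k)$.
\end{lemma}

\begin{proof}
Let $\emptyset\neq\cH\subset[J]$, and let $e_h\geq1$ for $h\in\cH$, with $e:=\sum e_h\leq k$. Comparing Euler products gives $\nu\fS(q\cH)=(1+O(1/y))\E\prod_{h\in\cH}\varrho_h$. We have $\Lambda^{e_h}=\Lambda\log^{e_h-1}$ except at proper prime powers, and classes with $(a,q)>1$ contribute only through proper prime powers. Theorem~\ref{tuples}, partial summation and~\eqref{choice} therefore give
\begin{align*}
\E_a\prod_{h\in\cH}\Lambda(a+hq)^{e_h}&=\frac{\fS(q\cH)}{\phi(q)}\int_0^q\prod_{h\in\cH}L_h^{e_h-1}\,dt+O(q^{-\kappa_n/2})\\
&=\E\prod_{h\in\cH}X_h^{e_h}+O\Big(\frac{(\log q)^e}y\Big).
\end{align*}
Each $k$-th power expands into $O(J^k)$ monomials, and those of degree $e$ have coefficients $O(\nu^{k-e})$. The lemma follows since $J^k\leq y$.
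\end{proof}

For a finitely supported real sequence $u=(u_h)_{h\geq1}$, put $Z(u):=\sum_hu_h(\varrho_h-\nu)$. When $u$ is the indicator of an interval, the next lemma follows from~\cite[Theorem 1]{MS04}. We adapt that proof; compare also~\cite{K}.

\begin{lemma}\label{sieve}
Assume that $\sum|u_h|\ll H$ and $\sum|u_{h+1}-u_h|\ll1$. Then $\E Z(u)^2\ll\sigma^2$, and for every fixed $k\geq1$,
\[
\E Z(u)^k=\mu_k\big(\E Z(u)^2\big)^{k/2}+O\big(\sigma^kH^{-1/(8k)}\big).
\]
\end{lemma}

\begin{proof}
Let $F(\alpha):=\min(H,\|\alpha\|^{-1})$, so that $\widehat u(\alpha):=\sum_hu_he(h\alpha)\ll F(\alpha)$. From $\varrho_h=\nu\sum_{r\mid P}\mu(r)c_r(m+h)/\phi(r)$ we get
\begin{equation}\label{fourier}
\nu^{-k}\,\E Z(u)^k=\sum_{\substack{r_1,\dots,r_k\mid P\\r_i>1}}\ \sum_{\substack{a_i\,(\mathrm{mod}\,r_i),\ (a_i,r_i)=1\\\sum a_i/r_i\in\Z}}\ \prod_{i=1}^k\frac{\mu(r_i)}{\phi(r_i)}\widehat u\Big(\frac{a_i}{r_i}\Big).
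\end{equation}
Since $\sum_{0<a<r}F(a/r)^2\ll rH$, we have $\E Z(u)^2\ll\nu^2HP/\phi(P)\ll\sigma^2$. Note also that $P/\phi(P)\ll\log H$.

We use two estimates of Montgomery and Vaughan. Call $(r_i)$ \emph{paired} if each value that occurs does so exactly twice. The first estimate~\cite[Lemmas 7 and 8]{MV86} (see also~\cite[\S1]{MS04} and~\cite[\S2]{L24}) is
\begin{equation}\label{MV1}
\sum_{(r_i)\text{ not paired}}\ \sum_{(a_i)}\ \prod_{i=1}^k\frac{F(a_i/r_i)}{\phi(r_i)}\ll H^{\frac k2-\frac1{7k}}\Big(\frac P{\phi(P)}\Big)^{2^k+k/2},
\end{equation}
with the ranges of~\eqref{fourier}. The second, in the form~\cite[Lemma 2]{MS04}, says that for squarefree $r_1,\dots,r_j>1$,
\begin{equation}\label{MV2}
\sum_{\substack{0<b_i<r_i\\\sum b_i/r_i\in\Z}}\ \prod_{i=1}^jF\Big(\frac{b_i}{r_i}\Big)\ll\frac{r_1\cdots r_j}{[r_1,\dots,r_j]}H^{j/2}.
\end{equation}

As $\nu^2H\ll\sigma^2$, estimate~\eqref{MV1} settles the case of odd $k$. For $k=2\ell$ it leaves $\mu_k$ pairings, each with distinct denominators $r_1,\dots,r_\ell$. Let $b_i/r_i$ be the sum modulo $1$ of the two fractions with denominator $r_i$. Consider first the terms with all $b_i=0$. By~\eqref{MV1} we may drop the condition that the $r_i$ be distinct, and these terms then give the main term.

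For $b\neq0$, the sum of $F(a/r)F(a'/r)$ over nonzero $a,a'$ with $a+a'\equiv b$ modulo $r$ is $\ll rF(b/r)\log H$, because one of the two factors is at most $2F(b/r)$. By~\eqref{MV2}, the terms of~\eqref{fourier} with exactly $j\geq1$ nonzero $b_i$ thus contribute
\[
\ll(H\log H)^{\ell-j}(H^{1/2}\log H)^j\sum_{r_1,\dots,r_j\mid P}\frac1{[r_1,\dots,r_j]}\prod_{i=1}^j\frac{r_i^2}{\phi(r_i)^2}\ll H^{\ell-1/2}(\log H)^{O(1)},
\]
which is acceptable.
\end{proof}

\begin{proposition}\label{model}
Put $v_0:=\nu\sum_hw_h^2(\log(hq)-W)$ and $\Sigma^2:=v_0+\E Z(w)^2$, where $Z(w)$ refers to the sequence $(w_h)$. Then $\Sigma\ll\sigma$, and for every fixed $k\geq1$,
\[
\E(Y^*)^k=\mu_k\Sigma^k+O\big(\sigma^k\lambda^{-1/(8k)}\big).
\]
\end{proposition}

\begin{proof}
We have $0\leq v_0\ll\sigma^2$, and Lemma~\ref{sieve} applies to $(w_h)$. This gives $\Sigma\ll\sigma$. Write $Y^*=Y_1+Z(w)$ with $Y_1:=\sum_hw_h(X_h-\varrho_h)$. Given $m$ and $t$, the variable $Y_1$ is a sum of independent centred variables of size $O(\log q)$, and its variance is
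\[
v=\sum_hw_h^2\varrho_h(L_h-W)=v_0+Z(u)\log q+O(\nu\log J),\qquad u_h:=\frac{w_h^2(L_h-W)}{\log q}.
\]
The sequence $u$ satisfies the hypotheses of Lemma~\ref{sieve}, uniformly in $t$. Hence $v-v_0$ is $O(\sigma^2\lambda^{-1/2})$ in every fixed $L^p$ norm.

For $i\geq2$, the $i$-th conditional cumulant of $Y_1$ is $O(v(\log q)^{i-2})$. Expressing moments through cumulants, we find that
\[
\E[Y_1^j\mid m,t]=\mu_jv^{j/2}+O\Big(\sum_{1\leq i<j/2}v^i(\log q)^{j-2i}\Big).
\]
This equals $\mu_jv_0^{j/2}$ up to an error of $L^2$ norm $O(\sigma^j\lambda^{-1/2})$. By Cauchy--Schwarz and Lemma~\ref{sieve},
\[
\E(Y^*)^k=\sum_{j=0}^k\binom kj\mu_j\mu_{k-j}v_0^{j/2}\big(\E Z(w)^2\big)^{(k-j)/2}+O\big(\sigma^k\lambda^{-1/(8k)}\big).
\]
The sum is the $k$-th moment of a sum of two independent centred Gaussians, so it equals $\mu_k\Sigma^k$.
\end{proof}

It remains to evaluate $\Sigma^2$.

\begin{lemma}\label{variance}
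We have $\Sigma^2=\nu H\big(\|\eta\|_2^2\log q+O((\log_2q)^6)\big)$. If $\eta=\eta_0$, then for every $\eps'>0$ we also have $\Sigma^2=\nu H\big(\log q+\beta_q+O_{\eps'}(q^{\eps'}H^{-1/4})\big)$.
\end{lemma}

\begin{proof}
Write $\fS(d):=\fS(\{0,d\})$. We have $\E\varrho_h^2=\nu W$, and $\E\varrho_h\varrho_{h'}=\nu\fS(q|h-h'|)+O(\nu W/y)$ for distinct $h,h'\in[J]$. The terms in $W$ cancel, and we are left with
\begin{equation}\label{Sigma}
\begin{gathered}
\Sigma^2/\nu=\sum_hw_h^2\log(hq)+\mathcal Q(w)+O(1),\\
\mathcal Q(w):=\sum_{h\neq h'}w_hw_{h'}\fS(q|h-h'|)-\nu\Big(\sum_hw_h\Big)^2.
\end{gathered}
\end{equation}
Let $\mathcal Q_\ell$ be the value of $\mathcal Q$ at the indicator of an interval of $\ell$ integers. For $0<\tau\leq\frac14$ and $\ell\geq1$,
\begin{equation}\label{FG}
\mathcal Q_\ell=-\ell(\log\ell-1-\beta_q)+O\Big(\nu\tau^{-2}\ell^{1-\tau}\prod_{p\mid q}(1+p^{\tau-1})\Big).
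\end{equation}
This is essentially~\cite[Proposition 3]{FG96}, and we recall the argument. One has $\sum_j\fS(qj)j^{-s}=\zeta(s)\zeta(s+1)G_q(s)$, where
\[
G_q(s):=\nu\prod_{p\mid q}\Big(1-\frac1{p^{1+s}}\Big)\prod_{p\nmid q}\Big(1-\frac1{p^{1+s}}\Big)\Big(1+\frac{p^{1-s}-1}{(p-1)^2}\Big).
\]
The last product is bounded for $\Re s\geq-\frac14$, uniformly in $q$. Moreover $\zeta(2)G_q(1)=\nu$, $G_q(0)=1$ and $G_q'(0)=\sum_{p\mid q}(\log p)/(p-1)$. We integrate the series against $2\ell^{s+1}/(s(s+1))$ and move the contour to $\Re s=-\tau$. The pole at $1$ gives $\nu\ell^2$, the pole at $0$ gives the main term of~\eqref{FG}, and the new line gives the error term.

Take $\tau=1/\log_2q$. The product in~\eqref{FG} is then $O((\log_2q)^3)$. Since $\beta_q\ll\log_2q$, we get
\[
\mathcal Q_\ell=-\ell\log H+O\big((\log_2q)^6(H+\ell\log(2+\ell/H))\big).
\]
With $d_\ell:=w_\ell-w_{\ell+1}$ and $\mathcal Q_0=0$, polarization gives
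\[
\mathcal Q(w)=\tfrac12\sum_{\ell,\ell'\geq1}d_\ell d_{\ell'}\big(\mathcal Q_\ell+\mathcal Q_{\ell'}-\mathcal Q_{|\ell-\ell'|}\big).
\]
Here $\sum d_\ell d_{\ell'}\min(\ell,\ell')=\sum w_h^2$. The hypothesis on $w$ gives $\sum|d_\ell|\ll1$ and $\sum|d_\ell|\,\ell\log(2+\ell/H)\ll H$. Hence
\[
\mathcal Q(w)=-(\log H)\sum_hw_h^2+O(H(\log_2q)^6).
\]
The first claim now follows from~\eqref{Sigma}, because $\sum w_h^2=H\|\eta\|_2^2+O(1)$ and $\sum w_h^2\log(h/H)\ll H$.

If $\eta=\eta_0$, then $(w_h)$ is the indicator of $[\ell]$ with $\ell=\lfloor H\rfloor$. The second claim follows from~\eqref{Sigma}, Stirling's formula and~\eqref{FG} with $\tau=\frac14$.
\end{proof}

\section{Moments and distribution}\label{sec6}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\kappa_n$ and $\cE_n$ be as in Theorem~\ref{tuples}, with the moduli $q\leq16$ added to $\cE_n$. Let $\vartheta$ be as in~\eqref{choice}. We may assume that $q$ is large. For $a\in[q]$,
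\[
\sqrt x\,\psi_\eta(x;q,a)=\sum_{h\geq0}\Lambda(a+hq)\,w\Big(\frac{h+a/q}H\Big)=\sum_hw_h\Lambda(a+hq)+O(\log q).
\]
Indeed $w$ has bounded variation, and the terms with $h>J$ contribute $\ll H(J/H)^{-\delta}\log q\ll\log q$. Since $\E Y^*=0$, Lemma~\ref{compare} gives $\E_aY(a)\ll\log q$. Subtracting the mean over $a$, we obtain
\[
\sqrt x\,\Big(\psi_\eta(x;q,a)-\frac{\psi_\eta(x,\chi_{0,q})}{\phi(q)}\Big)=Y(a)+O(\sigma\lambda^{-1/2}).
\]
By Lemma~\ref{compare} and Proposition~\ref{model}, $\E_aY(a)^k=\mu_k\Sigma^k+O(\sigma^k\lambda^{-1/(8k)})$ for $k\leq n$. One of $n-1$ and $n$ is even, so H\"older's inequality gives $\E_a|Y(a)|^k\ll\sigma^k$ for $k\leq n-1$. The binomial theorem now yields
\[
x^{n/2}M_n(x,q;\eta)=\mu_n\Sigma^n+O\big(\sigma^n\lambda^{-1/(8n)}\big).
\]
As $\sigma^2/x=(\log q)/\phi(q)$, the first part of Lemma~\ref{variance} gives~\eqref{main1}. If $H\geq q^\eps$, then $(\log q)^{n/2}\lambda^{-1/(8n)}\ll H^{-1/(9n)}$, and the second part with $\eps'=\eps/8$ gives~\eqref{main2}.
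\end{proof}

\begin{proof}[Proof of Corollary~\ref{hooley}]
We have $\lambda\geq x/(Q\log x)\to\infty$. If $\vartheta$ is small, then~\eqref{main1} shows that the summands with $q\notin\cE_n$ tend to $0$ uniformly. For $q\in\cE_n$ we use the trivial bound $\sqrt x\,\psi_\eta(x;q,a)\ll(x/Q)\log x$. These moduli contribute $\ll Q^{1-\kappa_n}(x^\vartheta\log x)^{ns}$, which is $o(Q)$ for small $\vartheta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{gauss}]
The Gaussian law is continuous and is determined by its moments. By the method of moments, there is therefore an integer $K=K(\eps)$ with the following property: any law whose first $K$ moments are within $1/K$ of $\mu_1,\dots,\mu_K$ has a distribution function within $\eps$ of the Gaussian one. The $n$-th moment of $E(x;q,a)$ is $(\phi(q)/\log q)^{n/2}M_n(x,q;\eta_0)$, and $\|\eta_0\|_2=1$. For $\vartheta$ small enough, \eqref{main1} gives the required closeness for all large $q\notin\cE_1\cup\dots\cup\cE_K$.
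\end{proof}

\end{document}
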